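\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\Dg}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\half}{\frac{1}{2}}
\newcommand{\supn}[1]{\|#1\|_\infty}

\begin{document}

\title[Convergence Rates on Path Space]{Convergence Rates on Path Space for the Euler Scheme with H\"older Coefficients}
\author{Claude}
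\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Euler scheme $X^n$ with $n$ steps for a uniformly elliptic SDE in $\R^d$ whose coefficients are only H\"older continuous, with any exponent $\alpha\in(0,1]$. We couple the scheme with the solution $X$ so that the uniform distance between their paths is $n^{-\alpha}$ up to logarithmic factors, both in the mean and in the sense of Prokhorov. Pathwise uniqueness is not needed. Under this coupling $\E|g(F(X))-g(F(X^n))|^p$ has the same order for every $g$ of bounded variation and every Lipschitz functional $F$ of the path such that $F(X)$ has a bounded density. A lower bound shows that the exponent $\alpha$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

The accuracy of the Euler scheme depends on the regularity of the equation and on the regularity of the quantity computed from it. Consider the equation
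$$dX_t=\sigma(t,X_t)\,dW_t+b(t,X_t)\,dt,\quad X_0=x_0,$$
in $\R^d$ for $t\in[0,1]$, and its Euler scheme $X^n$ with $n$ equal steps. For Lipschitz coefficients the strong error has order $1/2$, see P.E. Kloeden and E. Platen \cite{KP}. R. Avikainen \cite{A1,A2} proved for $d=1$ that
$$\E|g(X_1)-g(X_1^n)|^p\le Cn^{-\half+\varepsilon}$$
when $g$ has bounded variation and $X_1$ has a bounded density, and that no order above $1/2$ is possible. For a scalar $\alpha$-H\"older diffusion coefficient with $\alpha>1/2$, I. Gy\"ongy and M. R\'asonyi \cite{GR} obtained the strong order $\alpha-1/2$ in $L_1$. For $\alpha<1/2$ even pathwise uniqueness can fail, as shown by M.T. Barlow \cite{Bar}.

These rates concern a scheme driven by the same Brownian motion as the solution, whereas the bias of a simulation depends only on the law of the scheme. For functions of $X_1$ and smooth coefficients the bias has order one, even for bounded measurable functions under the nondegeneracy condition of V. Bally and D. Talay \cite{BT}. For elliptic equations with $\alpha$-H\"older coefficients the classical order is $\alpha/2$. It is due to R. Mikulevi\v{c}ius and E. Platen \cite{MP} for smooth test functions, and essentially the same order for the densities is due to V. Konakov and S. Menozzi \cite{KMe}. For additive noise, B. Jourdain and S. Menozzi \cite{JM} recently improved the known orders by using test functions as regular as the drift.

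Less is known for functionals of the whole path. A. Alfonsi, B. Jourdain and A. Kohatsu-Higa \cite{AJK} bounded the Wasserstein distance between the laws of the paths by $Cn^{-2/3+\varepsilon}$ for scalar elliptic equations with $\sigma^2\in C_b^4$ and $b\in C_b^3$. E. Cl\'ement and A. Gloter \cite{CG} reached $Cn^{-1}\log n$ for scalar equations with a linear diffusion coefficient, and A.M. Davie \cite{D} obtained order one for another scheme and smooth nondegenerate systems. Both works use the dyadic construction of Koml\'os, Major and Tusn\'ady \cite{KMT}. Prokhorov estimates for a wide class of path-dependent equations with irregular coefficients are given by Y. Hamaguchi and D. Taguchi \cite{HT}.

We determine the order on path space for H\"older coefficients, in every dimension and for every exponent. Suppose that $a=\sigma\sigma^\top$ is uniformly elliptic and that $a$ and $b$ are bounded and $\alpha$-H\"older continuous, where $0<\alpha\le1$. We construct a coupling of $X$ and $X^n$ such that, with $r_n=C(\log n)^cn^{-\alpha}$ and $n\ge2$,
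$$\Prob\Big(\sup_{t\le1}|X_t-X_t^n|>r_n\Big)\le r_n\quad\text{and}\quad\E\sup_{t\le1}|X_t-X_t^n|\le r_n .$$
Hence every Lipschitz functional $F$ of the path has bias $O(r_n)$. Moreover
$$\E|g(F(X))-g(F(X^n))|^p=O(r_n)$$
for every $g$ of bounded variation, provided that $F(X)$ has a bounded density. For autonomous equations this doubles the order of \cite{MP} and extends it to path functionals. For $\alpha=1$ it raises the order $2/3$ of \cite{AJK} to one, with Lipschitz coefficients and in any dimension. We also show that the exponent $\alpha$ cannot be increased, even for indicator functions of $X_1$.

We take the dyadic construction from \cite{KMT,CG,D} and the use of bridges from \cite{AJK}: the paths are built by repeatedly coupling the midpoints of bridges. Roughness causes two difficulties. First, the error of one step has relative size $n^{-\alpha/2}$. We show that its linear part is a divergence, so that it moves mass only over a short distance. Second, an error at the endpoints of a bridge must pass to the midpoint with a constant close to one, although the transition density is rough in its terminal variable. We show that the rough part is a common factor, which cancels in the law of the bridge. This is a discrete relative of the regularity of normalized adjoint solutions studied by P. Bauman \cite{Bau}. The density expansions are of parametrix type, as in \cite{KMa}.

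Section \ref{SecAss} fixes the assumptions. The density estimates are in Section \ref{SecDens}, where Lemma \ref{ratio} and Theorem \ref{weak} address the two difficulties above. Section \ref{SecCoup} builds the coupling and contains the main result, Theorem \ref{main}. It also yields Corollary \ref{stab}: up to logarithms, the law of the path is a Lipschitz function of the coefficients. Irregular functionals are treated in Section \ref{SecBV}. Section \ref{SecExt} gives all $L_p$-norms for Lipschitz coefficients, which may be unbounded. The lower bound is Theorem \ref{lower} in Section \ref{SecLow}. Two elementary lemmas on Gaussian densities are proved in Appendix \ref{App}.

\section{Assumptions}
\label{SecAss}

The time interval is $[0,1]$. We write $|\cdot|$ for the Euclidean norm and the operator norm, and $\supn{\cdot}$ for the supremum norm. Let $W$ be a Brownian motion of any finite dimension, and let $X$ be an $\R^d$-valued weak solution of
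\begin{equation}
\label{SDE}
dX_t=\sigma(t,X_t)\,dW_t+b(t,X_t)\,dt,\quad X_0=x_0 .
\end{equation}
Put $a=\sigma\sigma^\top$. Except in Section \ref{SecExt}, we assume that there are $\alpha\in(0,1]$ and $\Lambda\ge2$ such that
\begin{enumerate}
\item $\Lambda^{-1}I\le a(t,x)\le\Lambda I$ and $|b(t,x)|\le\Lambda$,
\item $|f(t,x)-f(s,y)|\le\Lambda(|t-s|^\alpha+|x-y|^\alpha)$ for $f\in\{a,b\}$.
\end{enumerate}
Then the martingale problem for $(a,b)$ is well posed \cite[Theorem 7.2.1]{SV}, so $X$ exists and is unique in law.

\begin{defn}[Euler scheme]
Let $t_i=i/n$ and $X_0^n=x_0$. For $t\in[t_i,t_{i+1}]$ set
$$X_t^n=X_{t_i}^n+\sigma(t_i,X_{t_i}^n)(W_t-W_{t_i})+b(t_i,X_{t_i}^n)(t-t_i).$$
\end{defn}

\begin{remark}
\label{conv}
The law of $X^n$ depends on $\sigma$ only through $a$, and it converges weakly to the law of $X$ on $C([0,1],\R^d)$. Indeed, the laws are tight because the coefficients are bounded, and every limit solves the martingale problem because they are continuous.
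\end{remark}

\begin{defn}
For two random elements $U,\hat U$ of a separable Banach space, or for their laws, and for $r\ge0$, let $\Pi_r(U,\hat U)$ be the minimum of $\Prob(\|U-\hat U\|>r)$ over all couplings. The Prokhorov distance is
$$d_P(U,\hat U)=\inf\{r>0:\Pi_r(U,\hat U)\le r\}.$$
\end{defn}

The metric $d_P$ induces weak convergence, and $\Pi_0$ is the total variation distance. Gluing two couplings gives
\begin{equation}
\label{tri}
\Pi_{r+r'}(U,U'')\le\Pi_r(U,U')+\Pi_{r'}(U',U'').
\end{equation}
Strassen's theorem \cite[Theorem 11.6.2]{Du} states that $\Pi_r(U,\hat U)\le\varepsilon$ if and only if $\Prob(U\in F)\le\Prob(\dist(\hat U,F)\le r)+\varepsilon$ for all closed sets $F$. When the laws depend measurably on a parameter, we choose the couplings as universally measurable functions of it, by the Jankov--von Neumann theorem.

\section{Transition Densities}
\label{SecDens}

In this section and in Section \ref{SubGen} we work in rescaled variables, in which a step has length one and the covariance of a step is close to $I$. Fix a number $N\ge N_0$ and an integer $1\le m\le e^N$. The letter $c$ denotes exponents that depend only on $d$ and may change from line to line, and
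$$f\lesssim g\quad\text{means}\quad|f|\le N^cg .$$
In particular $\sum_{j\le m}1/j\lesssim1$. Let $\delta=N^{-c_0}$. The constants $N_0$ and $c_0$ depend only on $d$. They are taken large enough for finitely many requirements below, those on $c_0$ being of the form $N^c\sqrt\delta\le1$. No exponent $c$ depends on $c_0$.

Let $0<\kappa\le\delta$. We are given a symmetric matrix field $A$ and a vector field $B$ on $\R^d$, both measurable, such that
\begin{equation}
\label{AB}
\begin{gathered}
|A-I|\le\delta,\qquad\sqrt m\,|B|\le\delta,\\
|A(x)-A(y)|+\sqrt m\,|B(x)-B(y)|\le\kappa(1+|x-y|).
\end{gathered}
\end{equation}
We put
$$\lambda_j=\kappa+j^{-1/2},\qquad\varrho=\kappa+\kappa^2\sqrt m .$$

Kernels are composed by $KK'(x,y)=\int K(x,w)K'(w,y)\,dw$ and act on functions by $Kf(x)=\int K(x,w)f(w)\,dw$. The symbols $\nabla_x$ and $\nabla_y$ refer to the first and second argument. Let $G_t(x,\cdot)$ be the density of $\Nor(x,tI)$, with $G_0$ the identity, and let
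$$\Gamma_t=G_{(1+1/N)t},\qquad\text{so that}\qquad\Gamma_s\Gamma_t=\Gamma_{s+t}.$$
The fields $A$ and $B$ may be different in each of the $m$ steps, and so may the kernels built from them. Products always run over consecutive steps, and a power such as $R^j$ means a product over $j$ consecutive steps. All bounds are uniform in the position of these steps, which is therefore left out of the notation.

\subsection{Smooth Coefficients}

Let $\bar A=G_1A$ and $\bar B=G_1B$. They satisfy the first line of \eqref{AB}, and the second line gives
\begin{equation}
\label{bar}
|A-\bar A|+\sqrt m\,|B-\bar B|\lesssim\kappa,\qquad|\nabla^k\bar A|+\sqrt m\,|\nabla^k\bar B|\lesssim\kappa
\end{equation}
for $k=1,2,3$. Our reference kernel $R(x,\cdot)$ is the density of $\Nor(x+\bar B(x),\bar A(x))$.

\begin{lemma}
\label{Rest}
For $1\le j\le m$ and $k\in\{0,1,2\}$ we have
\begin{gather}
\nabla_x^k(R^j-G_j)\lesssim\delta j^{-k/2}\Gamma_j,\label{R1}\\
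\nabla_yR^j\lesssim\lambda_j\Gamma_j,\qquad\nabla_x^3R^j\lesssim j^{-1}\lambda_j\Gamma_j.\label{R2}
\end{gather}
\end{lemma}

\begin{proof}
Let $E=R-G_1$ and $\Dg=\nabla_x+\nabla_y$. Then $\Dg G_t=0$, and integration by parts gives $\Dg(KK')=(\Dg K)K'+K\Dg K'$. For $1\le l\le m$, the function $EG_{l-1}(x,y)$ is the difference of the densities of $\Nor(\bar B(x),\bar A(x)+(l-1)I)$ and $\Nor(0,lI)$ at $y-x$. Lemma \ref{gauss}, the mean value theorem in the parameters, \eqref{bar} and $m^{-1/2}\le l^{-1/2}$ give
\begin{equation}
\label{EG}
\begin{gathered}
\nabla_x^k(EG_{l-1})\lesssim\delta l^{-1}\Gamma_l,\qquad\nabla_x^k\Dg(EG_{l-1})\lesssim\kappa l^{-1}\Gamma_l,\\
\nabla_y(EG_{l-1})\lesssim\delta l^{-3/2}\Gamma_l .
\end{gathered}
\end{equation}
With $H_l=ER^{l-1}$, telescoping yields
\begin{equation}
\label{duh}
R^j=G_j+\sum_{l=1}^jG_{j-l}H_l,\qquad H_l=EG_{l-1}+\sum_{i=1}^{l-1}(EG_{l-1-i})H_i .
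\end{equation}
We have $\sum_{i<l}(l-i)^{-1}i^{-1}\le4N/l$. Let $K=N^c$ be the constant in \eqref{EG}. If $8KN\delta\le1$, induction in the second identity gives $|H_l|\le2K\delta l^{-1}\Gamma_l$. After applying $\Dg$ to that identity, the same induction gives $\Dg H_l\lesssim\kappa l^{-1}\Gamma_l$. Derivatives in $x$ fall on the first factor of each product, so also
$$\nabla_x^kH_l\lesssim\delta l^{-1}\Gamma_l,\qquad\nabla_x^k\Dg H_l\lesssim\kappa l^{-1}\Gamma_l .$$
Insert these bounds in the first identity of \eqref{duh}. For $l<j$ we differentiate $G_{j-l}$ and use $\sum_{l<j}(j-l)^{-k/2}l^{-1}\lesssim j^{-k/2}$. For $l=j$ we differentiate $H_j$. This proves \eqref{R1} and
$$\nabla_x^k\Dg R^j\lesssim\kappa j^{-k/2}\Gamma_j .$$
The first bound in \eqref{R2} follows from $\nabla_y=\Dg-\nabla_x$. For $j\ge2$ and $i=\lfloor j/2\rfloor$ the second follows from
$$\nabla_x^3R^j=\nabla_x^2\Dg R^j-(\nabla_x^2R^i)(\nabla_yR^{j-i}),$$
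and for $j=1$ it follows from Lemma \ref{gauss}.
\end{proof}

The term $\kappa$ in $\lambda_j$ can be much larger than $j^{-1/2}$. The next lemma shows that it disappears if we work modulo multiples of the density itself.

\begin{lemma}
\label{ratio}
Let $1\le l\le k\le m$ and $y\in\R^d$.
\begin{enumerate}
\item If $|f|\le\Gamma_l(\cdot,y)$, there is a number $\beta\lesssim1$ such that
$$R^{k-l}f-\beta R^k(\cdot,y)\lesssim\sqrt{l/k}\;\Gamma_k(\cdot,y).$$
\item For every $e\in\R^d$ there is a number $\beta$ such that
$$e\cdot\nabla_y(R^k-G_k)(\cdot,y)-\beta R^k(\cdot,y)\lesssim\delta|e|k^{-1/2}\Gamma_k(\cdot,y).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta$ be the supremum of
$$\sqrt{k/l}\;\inf_\beta\sup_z\frac{|R^{k-l}f(z)-\beta R^k(z,y)|}{\Gamma_k(z,y)}$$
over all $l,k,y,f$ as in (i) and all positions in time. The choice $\beta=0$ shows that $\Theta<\infty$, and that the expression is $\lesssim1$ when $l>k/2$.

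Let $l\le k/2$. By \eqref{R1} we have $\int R^l(w,y)\,dw\ge1/2$. After subtracting a multiple of $R^l(\cdot,y)$ from $f$, we may therefore assume that $\int f=0$ and $f\lesssim\Gamma_l(\cdot,y)$. By Lemma \ref{div}, $f=\dv V$ with $V\lesssim\sqrt l\,\Gamma_l(\cdot,y)$. Telescoping in the other order gives
$$R^{k-l}f=G_{k-l}f+\sum_{i=1}^{k-l}R^{k-l-i}f_i,\qquad f_i=EG_{i-1}f .$$
Integration by parts shows that $G_{k-l}f\lesssim\sqrt{l/k}\,\Gamma_k(\cdot,y)$. We estimate $f_i$ by \eqref{EG}, once directly and once after integration by parts, and obtain
$$f_i\lesssim\frac\delta i\min\Big(1,\sqrt{\frac li}\Big)\Gamma_{l+i}(\cdot,y)\lesssim\frac\delta i\sqrt{\frac l{l+i}}\;\Gamma_{l+i}(\cdot,y).$$
Now apply the definition of $\Theta$ to $f_i$, with $l+i$ in place of $l$. Modulo a multiple of $R^k(\cdot,y)$, the $i$-th term of the sum is $\lesssim\Theta\delta i^{-1}\sqrt{l/k}\,\Gamma_k(\cdot,y)$. Summation gives $\Theta\le N^c+N^c\delta\Theta$, and so $\Theta\lesssim1$. The bound on $\beta$ follows by evaluating at $y$, because $R^k(y,y)\ge\half\Gamma_k(y,y)$ by \eqref{R1}.

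For (ii) write $R^k-G_k=\sum_{l=1}^kR^{k-l}EG_{l-1}$ and apply (i) to the functions $e\cdot\nabla_y(EG_{l-1})(\cdot,y)$. By \eqref{EG}, the errors add up to a constant $\lesssim\delta|e|\sum_ll^{-3/2}\sqrt{l/k}\lesssim\delta|e|k^{-1/2}$ times $\Gamma_k(\cdot,y)$.
\end{proof}

\subsection{Euler Scheme}

\begin{defn}[Admissible scheme]
An admissible scheme $Y$ is a continuous time Euler scheme on $[0,m]$ in which each unit step consists of one substep or of two equal substeps. Each substep uses a measurable diffusion matrix $A'$ and drift $B'$ with
$$|A'-A|+\sqrt m\,|B'-B|\le\kappa^2 .$$
The transition density over a unit step is denoted by $Q$.
\end{defn}

\begin{lemma}
\label{onestep}
Let $D=Q-R$. For $j,l\ge0$ with $j+l<m$ we have
\begin{gather}
DR^l\lesssim\kappa(1+l)^{-1}\Gamma_{1+l},\label{D1}\\
R^jDR^l\lesssim\kappa(1+l)^{-1}(\lambda_{1+j}+\lambda_{1+l})\Gamma_{j+l+1}.\label{D2}
\end{gather}
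\end{lemma}

\begin{proof}
Note first that
\begin{equation}
\label{par}
|A'(z)-\bar A(x)|+\sqrt m\,|B'(z)-\bar B(x)|\lesssim\kappa(1+|z-x|).
\end{equation}
Let $l=0$. With one substep, \eqref{D1} follows from \eqref{par} and Lemma \ref{gauss}. With two substeps, let $q_1,q_2$ be their kernels, and for fixed $x$ let $q(w,\cdot)$ be the density of $\Nor(w+\half\bar B(x),\half\bar A(x))$. Replacing one factor at a time, we get in the same way
\begin{equation}
\label{two}
q_1(x,z)q_2(z,y)-q(x,z)q(z,y)\lesssim\kappa\,\Gamma_{1/2}(x,z)\Gamma_{1/2}(z,y).
\end{equation}
Integration in $z$ gives \eqref{D1}.

Let $l\ge1$ and $u=R^l(\cdot,y)$. Start the scheme at $x$, and let $A_s,B_s$ be the values of the coefficients in use at time $s\in[0,1]$. Let $x+\xi_s$ be the point reached at time $1$ by following the scheme until time $s$ and then using the constant coefficients $\bar A(x),\bar B(x)$. Apply It\^o's formula along the scheme to the solution of the backward equation with these constant coefficients and terminal value $u$. This gives
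\begin{equation}
\label{ito}
\begin{aligned}
Du(x)=\int_0^1\E\Big[&\half(A_s-\bar A(x)):\nabla^2u(x+\xi_s)\\
&+(B_s-\bar B(x))\cdot\nabla u(x+\xi_s)\Big]ds .
\end{aligned}
\end{equation}
Let $x+\zeta_s$ be the point at which $A_s$ and $B_s$ are evaluated. Either $\zeta_s=0$ and $\xi_s$ is Gaussian, or $(\zeta_s,\xi_s-\zeta_s)$ are two consecutive conditionally Gaussian increments over time $1/2$. In both cases Lemma \ref{gauss} gives, for $0\le\tau\le1$,
\begin{equation}
\label{hyb}
\E\big[(1+|\zeta_s|)(1+|\xi_s|)\Gamma_l(x+\tau\xi_s,y)\big]\lesssim\Gamma_{l+\tau^2}(x,y)\lesssim\Gamma_{l+1}(x,y).
\end{equation}
Now \eqref{D1} follows from \eqref{ito}, \eqref{par}, \eqref{hyb} and \eqref{R1}.

If $j=0$ or $l=0$, then \eqref{D2} follows from \eqref{D1}. So let $j,l\ge1$. In \eqref{ito} we replace $x+\xi_s$ by $x$. By Taylor's formula, Lemma \ref{Rest} and \eqref{hyb},
\begin{equation}
\label{tay}
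Du-\half\tilde A:\nabla^2u-\tilde B\cdot\nabla u\lesssim\kappa l^{-1}\lambda_l\Gamma_{l+1}(\cdot,y),
\end{equation}
where $\tilde A(x)=\int_0^1\E A_s\,ds-\bar A(x)$ and $\tilde B$ is defined likewise. Up to an error $\lesssim\kappa^2$, the field $\tilde A$ equals $A-G_1A$ for one substep and $A-G_1A+\half(q_1A-A)$ for two. The same holds for $\sqrt m\,\tilde B$ in terms of $\sqrt m\,B$.

Let $f$ be an entry of $A$ or of $\sqrt m\,B$, let $p\in\{G_1,q_1\}$, and let $\psi\in W^{1,1}(\R^d)$. Exchanging the two variables gives
$$\int\psi\,(pf-f)=\half\iint\big[\psi(w)p(w,z)-\psi(z)p(z,w)\big](f(z)-f(w))\,dw\,dz .$$
By Lemma \ref{gauss}, with $t=1$ or $t=1/2$ respectively,
\begin{gather*}
(1+|z-w|)^2p(w,z)\lesssim\Gamma_t(w,z),\\
(1+|z-w|)\,|p(w,z)-p(z,w)|\lesssim\lambda_m\Gamma_t(w,z).
\end{gather*}
We also have $|f(z)-f(w)|\le\kappa(1+|z-w|)$ and $\|\psi(\cdot+e)-\psi\|_1\le|e|\,\|\nabla\psi\|_1$. Therefore
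\begin{equation}
\label{sym}
\int\psi\,(pf-f)\lesssim\kappa\big(\|\nabla\psi\|_1+\lambda_m\|\psi\|_1\big).
\end{equation}
Take for $\psi$ an entry of $R^j(x,\cdot)\nabla^2u$ or of $m^{-1/2}R^j(x,\cdot)\nabla u$. Lemma \ref{Rest} gives
$$\|\psi\|_1\lesssim l^{-1}\Gamma_{j+l}(x,y),\qquad\|\nabla\psi\|_1\lesssim l^{-1}(\lambda_j+\lambda_l)\Gamma_{j+l}(x,y).$$
Integrating \eqref{tay} against $R^j(x,\cdot)$ and using \eqref{sym}, we obtain \eqref{D2}.
\end{proof}

\begin{thm}
\label{weak}
For an admissible scheme and $1\le k\le m$ the following hold.
\begin{enumerate}
\item $Q^k-R^k\lesssim\kappa\Gamma_k$.
\item For every $x$ we have $Q^k(x,\cdot)-R^k(x,\cdot)=\dv V$ with $V\lesssim\varrho\,\Gamma_k(x,\cdot)$.
\item For every $y$ there is a number $\beta\lesssim1$ such that
$$Q^k(\cdot,y)-\beta R^k(\cdot,y)\lesssim\varrho k^{-1/2}\Gamma_k(\cdot,y).$$
\end{enumerate}
\end{thm}

\begin{proof}
We have $Q^k-R^k=\sum_{l=0}^{k-1}Q^{k-1-l}DR^l$. By \eqref{D1} and the smallness of $\kappa$, induction gives $Q^k\lesssim\Gamma_k$, and then (i). Using (i) in the same identity, we get
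$$Q^k-R^k=\sum_{l=0}^{k-1}R^{k-1-l}DR^l+Z,\qquad Z\lesssim\kappa^2\Gamma_k .$$
Let $j_l=\min(l,k-1-l)$, $n_l=j_l+l+1$ and $T_l=R^{j_l}DR^l$. The $l$-th term of the sum is $R^{k-n_l}T_l$. By \eqref{D2},
$$T_l\lesssim\tau_l\Gamma_{n_l},\qquad\tau_l=\frac\kappa{1+l}\big(\kappa+(1+l)^{-1/2}+(k-l)^{-1/2}\big).$$
Since $n_l\le2(1+l)$, we have
\begin{equation}
\label{sum}
\sum_l\tau_l\sqrt{n_l}\lesssim\kappa^2\sqrt k+\kappa\le\varrho,\qquad\sum_l\tau_l\lesssim\kappa .
\end{equation}
As $Q$ and $R$ are Markov kernels, $T_l(w,\cdot)$ and $Z(x,\cdot)$ have integral zero. By Lemma \ref{div} they are divergences of fields that are $\lesssim\tau_l\sqrt{n_l}\,\Gamma_{n_l}(w,\cdot)$ and $\lesssim\kappa^2\sqrt k\,\Gamma_k(x,\cdot)$, respectively. Integrating the former against $R^{k-n_l}(x,dw)$ and using \eqref{sum} proves (ii). For (iii), apply Lemma \ref{ratio}(i) to each function $T_l(\cdot,y)$ and use \eqref{sum} again.
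\end{proof}

\section{Coupling of Paths}
\label{SecCoup}

\subsection{General Approximation}
\label{SubGen}

We keep the setting of Section \ref{SecDens}. In this subsection $\Pi_r$ refers to a fixed norm $|\cdot|_*$ on $\R^d$ with $N^{-1}|z|\le|z|_*\le N|z|$, and to the corresponding supremum norm for paths. By the exponential martingale inequality we can fix $C_1=C_1(d)\ge2$ such that
\begin{equation}
\label{tail}
\Prob\Big(\sup_{s\le t}|M_s|>\half C_1\sqrt{Nt}\Big)\le e^{-5N}
\end{equation}
for every continuous martingale $M$ in $\R^d$ with $M_0=0$ and $d\langle M\rangle_s\le2I\,ds$.

The first lemma converts a divergence into a coupling.

\begin{lemma}
\label{transport}
Let $t>0$ and $v_s=v_0+s\dot v$ for $s\in[0,1]$. Put $\gamma_s=G_t(v_s,\cdot)$ and $\bar\gamma_s=\Gamma_t(v_s,\cdot)$. Suppose that the probability densities $\mu_s$ satisfy $|\mu_s-\gamma_s|\le\sqrt\delta\,\bar\gamma_s$ and
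$$\mu_s-\gamma_s=\mu_0-\gamma_0+\dv\int_0^sU_{s'}\,ds',\qquad|U_s|\le u\bar\gamma_s,$$
for a number $u>0$. Then $\Pi_r(\mu_0,\mu_1)\le e^{-3N}$ with $r=(1+1/N)|\dot v|_*+N^cu$.
\end{lemma}

\begin{proof}
We have $\partial_s\mu_s+\dv V_s=0$ with $V_s=\gamma_s\dot v-U_s$. On the ball $|z-v_s|\le C_1\sqrt{Nt}$ we have $\bar\gamma_s\le C\gamma_s$ with $C=e^{C_1^2/2}$, and hence $\gamma_s\le(1+\frac1{2N})\mu_s$. Thus $|V_s|_*\le r_1\mu_s$ on this ball, where
$$r_1=\Big(1+\frac1{2N}\Big)(|\dot v|_*+CNu).$$
Put $r_2=(|\dot v|_*+Nu)/(2N)$. By \eqref{tail}, the integral of $|V_s|_*$ outside the ball is at most $2Nr_2e^{-5N}$.

Let $\chi$ be a $C^1$ function that equals $1$ on $(-\infty,0]$ and $0$ on $[r_2,\infty)$, with $-2/r_2\le\chi'\le0$. For a closed set $F\neq\emptyset$ let $\psi_s(z)=\chi(\dist_*(z,F)-r_1s)$. Since $\mu_s$ and $V_s$ are integrable functions, mollification allows us to test the continuity equation with this bounded Lipschitz function. For almost every $s$ we get
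$$\frac d{ds}\int\psi_s\mu_s\ge\int|\chi'|\,\big(r_1\mu_s-|V_s|_*\big)\ge-4Ne^{-5N}\ge-e^{-3N}.$$
Hence $\mu_0(F)\le\mu_1(\dist_*(\cdot,F)\le r_1+r_2)+e^{-3N}$, and Strassen's theorem applies.
\end{proof}

\begin{defn}
A pair $(x,y)$ is $k$-regular if $|x-y|\le C_1\sqrt{Nk}$. For $2\le k\le m$ put $k_1=\lfloor k/2\rfloor$ and $k_2=k-k_1$. For $K\in\{Q,R,G,\Gamma\}$ the midpoint density is
$$\mu^K_{x,y}(z)=\frac{K^{k_1}(x,z)K^{k_2}(z,y)}{K^k(x,y)},$$
where $G^j=G_j$ and $\Gamma^j=\Gamma_j$.
\end{defn}

We have $\mu^G_{x,y}=G_t(v,\cdot)$ and $\mu^\Gamma_{x,y}=\Gamma_t(v,\cdot)$ with $t=k_1k_2/k$ and $v=(k_2x+k_1y)/k$. For a $k$-regular pair, the ratio $\Gamma_k(x,y)/G_k(x,y)$ lies between two positive constants that depend only on $d$. By \eqref{R1} and Theorem \ref{weak}(i), the same is then true of $\Gamma_k(x,y)/K^k(x,y)$ for $K\in\{Q,R\}$, and
\begin{equation}
\label{mid0}
\mu^K_{x,y}-\mu^G_{x,y}\lesssim\delta\mu^\Gamma_{x,y}.
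\end{equation}

\begin{lemma}
\label{midpoint}
Let $Q$ and $\hat Q$ belong to two admissible schemes for the same $A,B$. Let $2\le k\le m$, let $(x,y)$ and $(\hat x,\hat y)$ be $k$-regular, and suppose that $|x-\hat x|_*\le\Delta$ and $|y-\hat y|_*\le\Delta$. Then
$$\Pi_r\big(\mu^Q_{x,y},\mu^{\hat Q}_{\hat x,\hat y}\big)\le3e^{-3N}\qquad\text{with}\qquad r=(1+2/N)\Delta+N^c\varrho .$$
\end{lemma}

\begin{proof}
We first compare $Q$ with $R$ for the same endpoints, which we omit from the notation. By Theorem \ref{weak},
$$Q^{k_1}(x,\cdot)=R^{k_1}(x,\cdot)+\dv V,\qquad Q^{k_2}(\cdot,y)=\beta R^{k_2}(\cdot,y)+e,$$
with the bounds stated there. The product of these two functions is
$$\beta R^{k_1}R^{k_2}+\dv(\beta R^{k_2}V)+\big[Q^{k_1}e-\beta V\cdot\nabla R^{k_2}\big],$$
where all products are pointwise in $z$. Divide by $Q^k(x,y)$ and use \eqref{R1}. We get
$$\mu^Q=\beta'\mu^R+\dv V'+f,\qquad V'\lesssim\varrho\mu^\Gamma,\quad f\lesssim\varrho k^{-1/2}\mu^\Gamma,$$
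for some number $\beta'$. Integration shows that $\beta'-1\lesssim\varrho k^{-1/2}$. Lemma \ref{div}, applied to $(\beta'-1)\mu^R+f$, now gives $\mu^Q-\mu^R=\dv U$ with $U\lesssim\varrho\mu^\Gamma$. By \eqref{mid0} we can use Lemma \ref{transport} for $(1-s)\mu^R+s\mu^Q$ with $\dot v=0$. Thus $\Pi_{N^c\varrho}(\mu^Q,\mu^R)\le e^{-3N}$. The same holds for $\hat Q$ with the endpoints $(\hat x,\hat y)$.

Next we move the endpoints for $R$. Let $(x_s,y_s)$ run along the segment from $(x,y)$ to $(\hat x,\hat y)$. All these pairs are $k$-regular. Put
$$\rho_s(z)=R^{k_1}(x_s,z)R^{k_2}(z,y_s),$$
and define $g_s$ and $\bar g_s$ in the same way with $G$ and $\Gamma$. By \eqref{R1} and Lemma \ref{ratio}(ii), for each $s$ there is a number $\beta_s$ such that
$$\rho_s-g_s\lesssim\delta\bar g_s,\qquad\dot g_s\lesssim\Delta k^{-1/2}\bar g_s,\qquad\dot\rho_s-\beta_s\rho_s-\dot g_s\lesssim\delta\Delta k^{-1/2}\bar g_s .$$
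The derivative of the normalized density $\rho_s/\int\rho_s$ is
$$\frac{\dot\rho_s}{\int\rho_s}-\frac{\rho_s\int\dot\rho_s}{(\int\rho_s)^2}.$$
This expression does not change if $\dot\rho_s$ is replaced by $\dot\rho_s-\beta_s\rho_s$. Comparing it with the same expression for $g_s$, we obtain
$$\partial_s\big(\mu^R_{x_s,y_s}-\mu^G_{x_s,y_s}\big)\lesssim\delta\Delta k^{-1/2}\mu^\Gamma_{x_s,y_s}.$$
The left side has integral zero, so it is the divergence of a field $\lesssim\delta\Delta\mu^\Gamma_{x_s,y_s}$. The centre of $\mu^G_{x_s,y_s}$ moves with a velocity $\dot v$ that is a convex combination of $\hat x-x$ and $\hat y-y$, so $|\dot v|_*\le\Delta$. Lemma \ref{transport} and $N^c\delta\le1/N$ give
$$\Pi_{(1+2/N)\Delta}\big(\mu^R_{x,y},\mu^R_{\hat x,\hat y}\big)\le e^{-3N}.$$
The claim follows from \eqref{tri}.
\end{proof}

\begin{lemma}
\label{unit}
In the situation of Lemma \ref{midpoint}, let $k=1$. Then the laws of the two paths over the step, conditioned on their endpoints, have $\Pi_r\le10e^{-3N}$ with $r=2\Delta+N^c\kappa$.
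\end{lemma}

\begin{proof}
We compare the first path with the Brownian bridge from $x$ to $y$ with covariance matrix $\bar A(x)$. By \eqref{tail}, a standard Brownian bridge over time at most one is bounded by $C_1\sqrt N$ outside an event of probability $e^{-5N}$. Also, the matrix square root is Lipschitz near $I$.

With one substep, the conditioned path is a Brownian bridge with covariance matrix $A'(x)$. Using the same standard bridge for both paths gives a distance $\lesssim\kappa$.

With two substeps, \eqref{two} shows that the two densities of the value at time $1/2$ differ by $\lesssim\kappa\bar\gamma$, where $\bar\gamma=\Gamma_{1/4}(\frac{x+y}2,\cdot)$. By Lemma \ref{gauss}, both differ from $G_{1/4}(\frac{x+y}2,\cdot)$ by $\lesssim\delta\bar\gamma$. Lemmas \ref{div} and \ref{transport} couple these values within $N^c\kappa$, outside an event of probability $e^{-3N}$. The value of the Brownian bridge is within $N^c$ of $x$ outside an event of probability $e^{-5N}$. Given the values at time $1/2$, each path consists of two Brownian bridges, and by \eqref{par} the covariance matrices then differ by $\lesssim\kappa$. We again use the same standard bridges. In both cases $\Pi_{N^c\kappa}\le4e^{-3N}$.

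The second path is treated in the same way. Finally, by \eqref{bar}, the two Brownian bridges with covariance matrices $\bar A(x)$ and $\bar A(\hat x)$ can be coupled within $\Delta+N^c\kappa\Delta\le2\Delta$, outside an event of probability $e^{-5N}$.
\end{proof}

\begin{thm}
\label{local}
Let $Y$ and $\hat Y$ be admissible schemes for the same $A,B$, started at $x$ and $\hat x$.
\begin{enumerate}
\item We have $\Pi_{N^c\varrho}(Y_m,\hat Y_m)\le2e^{-3N}+N^c|x-\hat x|/\sqrt m$.
\item Let $\Delta\ge|x-\hat x|_*$. Every coupling of $Y_m$ and $\hat Y_m$ extends to a coupling of the paths such that
$$\Prob\Big(|Y_m-\hat Y_m|_*\le\Delta,\ \sup_{s\le m}|Y_s-\hat Y_s|_*>N^c(\Delta+\varrho)\Big)\le e^{-N}.$$
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{weak}(i) and (ii), \eqref{R1} and Lemma \ref{transport},
$$\Pi_{N^c\varrho}\big(Q^m(x,\cdot),R^m(x,\cdot)\big)\le e^{-3N},$$
and likewise for $\hat Q$ and $\hat x$. By \eqref{R1} with $k=1$, the total variation distance between $R^m(x,\cdot)$ and $R^m(\hat x,\cdot)$ is $\lesssim|x-\hat x|/\sqrt m$. This proves (i).

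For (ii), split $[0,m]$ into intervals of lengths $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$, and continue in this way until all intervals have length one. There are at most $2N$ rounds of splitting and fewer than $2m$ intervals in all. Put
$$\Delta_0=\Delta,\qquad\Delta_{j+1}=(1+2/N)\Delta_j+N^c\varrho,$$
with $c$ from Lemma \ref{midpoint}. Then $\Delta_j\lesssim\Delta+\varrho$ for $j\le2N$.

Suppose that both schemes have been constructed at the endpoints of the intervals present after $j$ rounds. For each such interval of length $k\ge2$ we draw the two midpoint values, independently for different intervals. If both endpoint pairs are $k$-regular and within $\Delta_j$ of each other, we use the coupling of Lemma \ref{midpoint}. Otherwise we use the product of the two midpoint laws. After the last round we fill in the unit intervals in the same manner with Lemma \ref{unit}. At every stage the conditional law of the new values of $Y$, given everything drawn so far, is the product of its own bridge laws. By the Markov property $Y$ has the correct law, and so has $\hat Y$.

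By \eqref{tail} and the bound on the drift, a given interval fails to be regular for a given scheme with probability at most $e^{-5N}$. Each use of one of the two lemmas fails with conditional probability at most $10e^{-3N}$. The total probability of these events is at most $24me^{-3N}\le e^{-N}$. Outside them, $|Y_m-\hat Y_m|_*\le\Delta$ implies by induction that the distance is at most $\Delta_j$ at all points present after $j$ rounds. Lemma \ref{unit} then bounds it on all of $[0,m]$.
\end{proof}

\subsection{Euler Scheme}

We return to the equation \eqref{SDE}. From now on $c',c_1,c_2$ denote exponents that depend only on $d$ and $\alpha$.

\begin{lemma}
\label{compare}
Let $(a,b)$ and $(\hat a,\hat b)$ satisfy the assumptions (i) and (ii), with $\supn{a-\hat a}+\supn{b-\hat b}\le n^{-\alpha}$. Let $\hat X$ be the Euler scheme for $(\hat a,\hat b)$ started at $x_0$, with $n$ or $2n$ steps. If $N\ge\max(N_0,\Lambda,\log n)$, then
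$$d_P(X^n,\hat X)\le N^{c'}n^{-\alpha}.$$
\end{lemma}

\begin{proof}
Let $h=1/n$ and $L=\lceil N^{c_1}\rceil$, where $c_1$ is chosen below. We may assume that $n\ge N^{c_2}$ for any fixed $c_2$, since otherwise the bound exceeds one for $c'\ge c_2$. Divide the $n$ steps into $L$ blocks, each having a number $m$ of steps with $1/(2L)\le mh\le2/L$.

Consider a block that starts at time $t_0$, with the two schemes at points $x$ and $\hat x$ such that $|x-\hat x|\le\sqrt{mh}$. Let $P$ be the projection onto the closed ball with centre $x$ and radius $N^2\sqrt{mh}$. We localize both schemes by replacing each coefficient $f(t,z)$ with $f(t,Pz)$. By \eqref{tail}, each scheme leaves the ball during the block with probability at most $e^{-5N}$, and otherwise it agrees with its localized version.

Let $S=a(t_0,x)^{1/2}$ and $|y|_*=|Sy|$. Introduce the variables $s,y$ by $t=t_0+hs$ and $z=x+\sqrt h\,Sy$. The first localized scheme then has unit steps, and in step $i=0,\dots,m-1$ its coefficients are
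$$A(y)=S^{-1}a(t_0+ih,Pz)S^{-1},\qquad B(y)=\sqrt h\,S^{-1}b(t_0+ih,Pz).$$
The assumptions give
$$|A-I|\le2N^4(mh)^{\alpha/2},\qquad\sqrt m\,|B|\le N^2\sqrt{mh},$$
and we fix $c_1$ so large that both bounds are at most $\delta$. The second line of \eqref{AB} holds with
$$\kappa=N^3h^{\alpha/2},$$
and $\kappa\le\delta$ for large $c_2$. The coefficients of the second localized scheme satisfy $|A'-A|+\sqrt m\,|B'-B|\le4N^2h^\alpha\le\kappa^2$. Thus both schemes are admissible. Distances in the original variables are $\sqrt h\,|\cdot|_*$, and since $\alpha\le1$,
$$\sqrt h\,\varrho=\sqrt h\,\kappa+\kappa^2\sqrt{mh}\le2N^6h^\alpha .$$

By Theorem \ref{local}(i) there is a number $r_0=N^ch^\alpha$, independent of $x$ and $\hat x$, such that the endpoints of the localized schemes can be coupled within $r_0$, outside an event of probability
\begin{equation}
\label{fail}
2e^{-3N}+N^c|x-\hat x|/\sqrt{mh}.
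\end{equation}
For large $c_2$ we have $r_0\le\sqrt{mh}$. Suppose that $|x-\hat x|\le r_0$. Theorem \ref{local}(ii) and gluing then give a coupling of the original schemes over the block in which the endpoints are within $r_0$ and the paths are within $N^cr_0$, outside an event of probability $2e^{-N}+N^cr_0\sqrt L$.

We use this coupling block after block. After a first exceptional event we let the schemes run independently. Both schemes have the correct laws by the Markov property, and
$$\Pi_{N^cr_0}(X^n,\hat X)\le L\big(2e^{-N}+N^cr_0\sqrt L\big).$$
As $e^{-N}\le1/n$, this proves the lemma.
\end{proof}

\begin{thm}
\label{main}
Suppose that the assumptions (i) and (ii) hold. There is an exponent $c'=c'(d,\alpha)$ such that for every $n\ge1$ and
$$r_n=(\Lambda+\log n)^{c'}n^{-\alpha}$$
there is a coupling of $X$ and $X^n$ with
$$\Prob\big(\supn{X-X^n}>r_n\big)\le r_n\qquad\text{and}\qquad\E\supn{X-X^n}\le r_n .$$
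\end{thm}

\begin{proof}
Apply Lemma \ref{compare} to the schemes with $2^jn$ and $2^{j+1}n$ steps, taking $N=N_0+\Lambda+\log n+j$. By Remark \ref{conv} and the triangle inequality,
$$d_P(X^n,X)\le\sum_{j\ge0}(N_0+\Lambda+\log n+j)^{c'}2^{-j\alpha}n^{-\alpha}.$$
Since $\Lambda\ge2$, constants can be absorbed by increasing $c'$, and the first inequality follows.

Both $Z=X$ and $Z=X^n$ satisfy $\Prob(\supn{Z-x_0}>\Lambda+u)\le2de^{-u^2/(2d\Lambda)}$. Hence $\E(\supn{Z-x_0}-M)_+\le C\Lambda/n$ for $M=C(\Lambda+\log n)$ and a suitable $C=C(d)$. For the same coupling this gives
$$\E\supn{X-X^n}\le r_n+2Mr_n+2C\Lambda/n,$$
and we increase $c'$ once more.
\end{proof}

\begin{remark}
Under this coupling $X$ and $X^n$ are driven by different Brownian motions, and the construction looks ahead in time. It measures the error in law of the ordinary Euler scheme, and we do not propose it as an algorithm. We have not tried to optimize $c'$.
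\end{remark}

\begin{cor}
\label{stab}
Let $X$ and $\hat X$ start at $x_0$ and solve equations whose coefficients $(a,b)$ and $(\hat a,\hat b)$ satisfy (i) and (ii). If $\supn{a-\hat a}+\supn{b-\hat b}\le\varepsilon\le1$, then
$$d_P(X,\hat X)\le(\Lambda+\log(1/\varepsilon))^{c'}\varepsilon .$$
\end{cor}

\begin{proof}
Take $n=\lfloor\varepsilon^{-1/\alpha}\rfloor$, so that $\varepsilon\le n^{-\alpha}\le2\varepsilon$. Compare each solution with its Euler scheme by Theorem \ref{main}, and the two schemes by Lemma \ref{compare}.
\end{proof}

\section{Functions of Bounded Variation}
\label{SecBV}

Let $V(g)$ be the total variation of $g:\R\to\R$. The following lemma is a version of Avikainen's estimate \cite[Section 4]{A1} for closeness in probability.

\begin{lemma}
\label{BV}
Let $U$ and $\hat U$ be real random variables with $\Prob(|U-\hat U|>r)\le\varepsilon$, and suppose that $U$ has a bounded density $f_U$. If $V(g)<\infty$ and $1\le p<\infty$, then
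$$\E|g(U)-g(\hat U)|^p\le V(g)^p\,(2r\sup f_U+\varepsilon).$$
\end{lemma}

\begin{proof}
Since $|g(U)-g(\hat U)|\le V(g)$, it suffices to take $p=1$. Let $T_g(u)$ be the variation of $g$ on $(-\infty,u]$. If $|U-\hat U|\le r$, then $|g(U)-g(\hat U)|\le T_g(U+r)-T_g(U-r)$. It remains to note that $\int(T_g(u+r)-T_g(u-r))\,du\le2rV(g)$.
\end{proof}

\begin{thm}
\label{functionals}
Let $r_n$ and the coupling be as in Theorem \ref{main}, and let $F:C([0,1],\R^d)\to\R$ be Lipschitz continuous.
\begin{enumerate}
\item We have $|\E F(X)-\E F(X^n)|\le\Lip(F)\,r_n$.
\item If $F(X)$ has a bounded density $f$, $V(g)<\infty$ and $1\le p<\infty$, then
$$\E|g(F(X))-g(F(X^n))|^p\le V(g)^p\big(1+2\Lip(F)\sup f\big)\,r_n .$$
\item For every Borel set $H$ of paths,
$$\E|\chi_H(X)-\chi_H(X^n)|\le r_n+\Prob\big(\dist(X,\partial H)\le r_n\big).$$
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion is immediate, and the second follows from Lemma \ref{BV}. For the third, if exactly one of the two paths belongs to $H$, then the segment between them meets $\partial H$.
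\end{proof}

\begin{remark}
\label{dens}
One coupling serves for all $F$, $g$ and $H$. If $F(X)$ is a coordinate of $X_1$, its density is bounded by a constant depending only on $d$, $\alpha$ and $\Lambda$. This follows from the Gaussian upper bound for the fundamental solution \cite[Chapters 1 and 9]{F}.
\end{remark}

\section{Extension}
\label{SecExt}

For Lipschitz coefficients we obtain all moments. Since $r_n$ depends polynomially on $\Lambda$, we can also drop boundedness and uniform ellipticity. In place of (i) and (ii) assume that
\begin{enumerate}
\item[(iii)] $|f(t,x)-f(s,y)|\le K\big(|x-y|+(1+|x|)|t-s|\big)$ for $f\in\{\sigma,b\}$,
\item[(iv)] $\sup_{t\le1}|a(t,X_t)^{-1}|\in L_q$ for all $q<\infty$.
\end{enumerate}
Under (iii), the norms $\supn X$ and $\supn{X^n}$ are bounded in every $L_q$ uniformly in $n$, and with a common Brownian motion $\supn{X-X^n}$ is $O(n^{-1/2})$ in every $L_q$, see \cite[Chapter 5]{BL}.

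\begin{thm}
\label{lip}
Suppose that (iii) and (iv) hold, and let $\varepsilon>0$. For each $n$ there is a coupling of $X$ and $X^n$ such that for all $1\le p<\infty$
$$\big(\E\supn{X-X^n}^p\big)^{1/p}\le C_{p,\varepsilon}\,n^{-1+\varepsilon},$$
where $C_{p,\varepsilon}$ does not depend on $n$.
\end{thm}

\begin{proof}
Call a probability negligible if it is $O(n^{-M})$ for every $M$. Let $\theta>0$ be small and $n$ large.

Suppose first that (i) and (ii) hold with $\alpha=1$ and $\Lambda\le n^\theta$, and that $\sigma$ and $b$ are Lipschitz in $x$ with a fixed constant. We repeat the proof of Lemma \ref{compare} for $X^n$ and $X^{2n}$ with $N=n^\theta$, changing only the coupling of the endpoints of a block. Run the first localized scheme from both $x$ and $\hat x$ with a common Brownian motion. Its coefficients have the same Lipschitz constant as the original ones. By the usual one-step moment estimate, the $L_q$-distance between the two endpoints is at most $e^{C_qmh}|x-\hat x|$, where $C_q$ does not depend on $n$ or $\Lambda$. Then glue this to the coupling in \eqref{fail} of the two localized schemes started at the same point $\hat x$. That coupling adds a distance at most $r_0$ and fails with probability at most $2e^{-3N}$.

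Let $D_i$ be the resulting distance at the end of block $i$. Put $D_i=0$ if that coupling fails, or if an exceptional event has occurred in an earlier block. We now also count $D_i>n^\theta Lr_0$ as exceptional, and we use this threshold in Theorem \ref{local}(ii). For small $\theta$ it is below $\sqrt{mh}$, as the localization requires. We have
$$\|D_{i+1}\|_q\le e^{C_qmh}\|D_i\|_q+r_0,$$
so that $\|D_i\|_q\le e^{C_q}Lr_0$. By Markov's inequality with arbitrary $q$, the union of all exceptional events has negligible probability. Therefore $\Pi_r(X^n,X^{2n})$ is negligible for $r=n^{-1+c'\theta}$. We apply this to all $2^jn$ and use \eqref{tri} and Remark \ref{conv}. It follows that
\begin{equation}
\label{negl}
\Pi_r(X^n,X)\text{ is negligible for }r=Cn^{-1+c'\theta},
\end{equation}
uniformly over the coefficients considered.

In the general case let $\rho=n^{\theta/3}$, and let $P$ be the projection onto the ball $|x|\le\rho$. The function $\ell(t,x)=\min_{|e|=1}|\sigma(t,x)^\top e|$ satisfies the estimate in (iii). Define
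$$\sigma_\rho(t,x)=\Big(\sigma(t,Px),\ \big(\rho^{-1}-\ell(t,Px)\big)_+I\Big),\qquad b_\rho(t,x)=b(t,Px),$$
where $d$ columns have been added to $\sigma$. These coefficients are Lipschitz in $x$ with a constant independent of $\rho$, and $\sigma_\rho\sigma_\rho^\top\ge\half\rho^{-2}I$. They satisfy (i) and (ii) with $\alpha=1$ and $\Lambda=C\rho^2\le n^\theta$, so \eqref{negl} holds for them. They define the same equation as $\sigma,b$ on the set $\{|x|\le\rho,\ \ell\ge1/\rho\}$.

By (iv) and the moment bounds, $(t,X_t)$ stays in $\{|x|\le\rho/2,\ \ell\ge2/\rho\}$ outside an event of negligible probability. With a common Brownian motion, $\supn{X-X^n}\le n^{-1/4}$ outside another such event. Hence both $X$ and $X^n$ agree with their truncated versions up to negligible probability, and \eqref{negl} holds for the original equation. H\"older's inequality and the moment bounds control the contribution of the exceptional event to every $L_p$-norm. Finally choose $\theta$ with $c'\theta\le\varepsilon$.
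\end{proof}

\begin{remark}
By \eqref{negl} and Lemma \ref{BV}, the error in Theorem \ref{functionals}(ii) is $O(n^{-1+\varepsilon})$ under (iii) and (iv). These assumptions hold for the geometric Brownian motion, for which \cite[Section 7]{A1} gives the lower bound $n^{-1/2}$ with a common Brownian motion. That barrier is thus a property of the coupling and not of the law of the scheme.
\end{remark}

\section{Lower bound}
\label{SecLow}

We show that the exponent $\alpha$ is optimal over the class given by (i) and (ii), already for scalar autonomous equations without drift.

\begin{thm}
\label{lower}
Let $0<\alpha\le1$. There is $C>0$ such that for every large $n$ there is a function $a=a(x)$ on $\R$ that satisfies (i) and (ii) with $\Lambda=2$ and has the following property. For $b=0$, $x_0=0$ and every coupling, each of the quantities
$$\sup_{K\in\R}\big|\Prob(X_1\ge K)-\Prob(X_1^n\ge K)\big|,\qquad\E|X_1-X_1^n|,\qquad d_P(X,X^n)$$
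is at least $Cn^{-\alpha}/\log n$.
\end{thm}

\begin{proof}
Let $\omega=\sqrt{20n}$, $\varepsilon=\half\omega^{-\alpha}$ and
$$a(x)=1+\varepsilon\cos(\omega x).$$
Then $\half\le a\le\frac32$ and $|a(x)-a(y)|\le\varepsilon\min(2,\omega|x-y|)\le|x-y|^\alpha$.

The harmonic mean of $a$ over a period is $\bar a=\sqrt{1-\varepsilon^2}$. The periodic function $2(1-\bar a/a)$ has mean zero and is $O(\varepsilon)$. It is therefore the second derivative of a periodic function $u=O(\varepsilon/n)$. Since $\half au''=a-\bar a$, It\^o's formula gives
$$\E X_1^2=\E\int_0^1a(X_t)\,dt=\bar a+\E u(X_1)-u(0)\le1-\frac{\varepsilon^2}2+O(\varepsilon/n).$$
For the scheme let $c_i=\E\cos(\omega X^n_{t_i})$. As $\omega^2/(2n)=10$,
$$c_{i+1}=\E\Big[\cos(\omega X^n_{t_i})\exp\big(-10-10\varepsilon\cos(\omega X^n_{t_i})\big)\Big].$$
Thus $|c_{i+1}|\le e^{-10}|c_i|+10e^{-5}\varepsilon$, and so $|c_i|\le e^{-10i}+\varepsilon/10$. It follows that
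$$\E(X_1^n)^2=1+\frac\varepsilon n\sum_{i<n}c_i\ge1-\frac{\varepsilon^2}{10}-\frac{2\varepsilon}n .$$
Since $\varepsilon/n=o(\varepsilon^2)$, we have $\E(X_1^n)^2-\E X_1^2\ge\varepsilon^2/3$ for large $n$.

Both variables satisfy $\Prob(|\cdot|>v)\le2e^{-v^2/3}$. With $M=\sqrt{6\log n}$ and $\varphi(x)=\min(x^2,M^2)$, replacing the square by $\varphi$ changes each expectation by at most $6n^{-2}$. Hence for large $n$
$$\E\varphi(X_1^n)-\E\varphi(X_1)\ge\frac{\varepsilon^2}4=\frac{(20n)^{-\alpha}}{16}.$$
The function $\varphi$ has total variation $2M^2$, Lipschitz constant $2M$ and values in $[0,M^2]$. The left side is therefore at most $2M^2$ times the first quantity, $2M$ times the second, and $2M+M^2$ times the third.
\end{proof}

\begin{remark}
The first quantity bounds $\sup_K\E|\chi_{[K,\infty)}(X_1)-\chi_{[K,\infty)}(X_1^n)|$ from below for every coupling. In view of Remark \ref{dens}, Theorem \ref{main} and Theorem \ref{functionals}(i) and (ii) are thus optimal up to powers of $\log n$. The exact powers remain open, and so does the order of the $L_p$-norms with $p>1$ when $\alpha<1$.
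\end{remark}

\appendix

\section{}
\label{App}

We use the notation of Section \ref{SecDens}. Let $\phi(v,S;z)$ be the density of $\Nor(v,S)$ at $z$. Its derivatives in $v$ agree up to sign with those in $z$.

\begin{lemma}
\label{gauss}
Let $t\ge1/2$, $|S-tI|\le2\delta t$ and $|v|\le2\delta$. For $0\le i,j,k\le5$ we have
$$\big(1+|z|/\sqrt t\big)^k\,\nabla_S^i\nabla_z^j\phi(v,S;z)\lesssim t^{-i-j/2}\,\Gamma_t(0,z).$$
\end{lemma}

\begin{proof}
By scaling we may take $t=1$ and $|v|\le3\delta$. The left side is then bounded by a polynomial in $|z|$ of bounded degree times $\exp(-\half(z-v)\cdot S^{-1}(z-v))$. Moreover
$$(z-v)\cdot S^{-1}(z-v)\ge(1-2\delta)|z-v|^2\ge(1-3\delta)|z|^2-9\delta .$$
If $\delta\le1/(12N)$, the exponential is thus at most $C(d)e^{-|z|^2/(8N)}\Gamma_1(0,z)$. The factor $e^{-|z|^2/(8N)}$ absorbs the polynomial at the cost of a power of $N$.
\end{proof}

\begin{lemma}
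\label{div}
Let $\phi$ be the density of $\Nor(v,tI)$, and let $f$ be measurable with $|f|\le\phi$ and $\int f=0$. Then $f=\dv V$ in the sense of distributions, where $|V|\le C(d)\sqrt t\,\phi$. The field $V$ is given by a formula that is linear in $f$ and preserves measurable dependence on parameters.
\end{lemma}

\begin{proof}
We may take $v=0$ and $t=1$. Let $\gamma$ be the standard normal density on $\R$, and put
$$f_k(z)=\gamma(z_1)\cdots\gamma(z_k)\int_{\R^k}f(u,z_{k+1},\dots,z_d)\,du .$$
Then $f_0=f$, $f_d=0$ and $|f_k|\le\phi$. The difference $f_{k-1}-f_k$ has integral zero in the variable $z_k$. Let $V_k$ be its integral in that variable from $-\infty$ to $z_k$, which is also minus its integral from $z_k$ to $\infty$. Then $\dv V=\sum_k(f_{k-1}-f_k)=f$. The bound follows from $\int_{|s|}^\infty\gamma\le2\gamma(s)$.
\end{proof}

\end{document}
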